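\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}

\begin{document}

\begin{center}
{\large\textbf{Partial Riesz balayage and the inner ball conjecture\\ of Gustafsson and Sakai}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{12pt}

{\footnotesize\textbf{Abstract.} We study the partial balayage of a compactly supported measure $\mu\geqslant0$ to Lebesgue measure, for the Riesz kernels $|x-y|^{\alpha-n}$ on $\R^n$, where $0<\alpha\leqslant2$ and $\alpha<n$. We prove that its noncoincidence set is a union of balls centred in the convex hull of the support of $\mu$. For $\alpha=2$ this establishes, in every dimension $n\geqslant3$, the inner ball conjecture of Gustafsson and Sakai, who proved the planar case. It gives a sharp upper bound for the curvature of the free boundary in the obstacle problem and in Hele-Shaw flow. We obtain the same inner ball property for the porous medium equation and the one-phase Stefan problem. The balayage is constructed as the strong and vague limit of a minimizing family in a Gauss variational problem. The family is chosen so that its weighted potentials have a hidden convexity, which is preserved by convolution with the heat kernel.\par}

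{\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification: Primary 31B15, 35R35; Secondary 31C15, 76S05.}
\footnotetext{Key words: Gauss variational problem, partial balayage, quadrature domains, obstacle problem, inner ball condition, porous medium equation.}}

\markboth{\emph{Partial Riesz balayage}}{\emph{The inner ball conjecture}}

\section{Statement of the problem}\label{sec-1}

\subsection{Basic assumptions and general facts}\label{sec-gen}
Let $n\geqslant2$ and $0<\alpha\leqslant2$. Unless the contrary is stated, we also suppose that $\alpha<n$. With $p_t(x):=(4\pi t)^{-n/2}e^{-|x|^2/4t}$ the heat kernel, we normalize the $\alpha$-Riesz kernel by
\begin{equation}\label{kappa}
\kappa(x):=\frac1{\Gamma(\alpha/2)}\int_0^\infty p_t(x)\,t^{\alpha/2-1}\,dt={\rm const}\cdot|x|^{\alpha-n}.
\end{equation}
The {\it potential} of a Radon measure $\nu$ is $U^\nu:=\kappa*\nu$, and its {\it energy} is $\|\nu\|^2:=\int U^\nu\,d\nu$. For $\alpha=2$ we have $-\Delta U^\nu=\nu$. We write $m$ for Lebesgue measure, $S(\nu)$ for the support of $\nu$, and $B(c,r)$ for an open ball. A locally integrable function $g$ is identified with the measure $g\,m$.

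Two classical facts will be used (see \cite[Section~I.4]{L} and \cite{F}). First, $\kappa$ is {\it strictly positive definite}, so that $\|\cdot\|$ is a pre-Hilbert norm on the signed measures of finite energy. It defines the {\it strong} topology. Second, $\kappa$ is {\it perfect}: a strong Cauchy sequence of positive measures of finite energy converges to a positive measure of finite energy, both strongly and {\it vaguely} (that is, against continuous functions of compact support).

\subsection{Statement of the problem}\label{sec-st}
$\bullet$ Throughout, $\mu\ne0$ is a positive measure of compact support, possibly of infinite energy, and $K$ is the convex hull of $S(\mu)$.

Consider the external field $f:=-U^\mu$ and the class
\[\mathcal A:=\bigl\{\nu:\ 0\leqslant\nu\leqslant m,\ \ \nu(\R^n)<\infty\bigr\}.\]
Measures of this class have bounded continuous potentials (Lemma~\ref{l-unif}). Hence $\int U^\mu\,d\nu=\int U^\nu\,d\mu<\infty$, and the {\it Gauss functional}
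\[I_f(\nu):=\|\nu\|^2+2\int f\,d\nu\]
is finite on $\mathcal A$.

\begin{theorem}\label{th-ex}
There is exactly one $\lambda\in\mathcal A$ with the following properties:
\begin{itemize}
\item[$(\mathcal P_1)$] $U^\lambda\leqslant U^\mu$ on $\R^n$.
\item[$(\mathcal P_2)$] $\lambda=m$ on the open set $\{U^\lambda<U^\mu\}$.
\end{itemize}
This $\lambda$ is the unique minimizer of $I_f$ over $\mathcal A$, and $\lambda(\R^n)\leqslant\mu(\R^n)$.
\end{theorem}

The measure $\lambda$ is called {\it the partial balayage} of $\mu$ to $m$.\footnote{For $\alpha=2$, Theorem~\ref{th-ex} is well known \cite{Sa82,GS94,Gu}. For a related long-range model see \cite{FJ}, and for recent work on Riesz energy problems with an upper constraint see \cite{CDLO}. We prove the theorem in Section~\ref{sec-pr1} because we need the approximation constructed there.} We put
\begin{equation}\label{u}
u:=U^\mu-U^\lambda,\qquad\Omega:=\{u>0\},
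\end{equation}
and call $\Omega$ {\it the noncoincidence set}. For $\alpha=2$, the function $u\geqslant0$ solves the obstacle problem $\Delta u=1_\Omega$ outside $S(\mu)$. The sets $\Omega$ then describe quadrature domains for subharmonic functions, weak solutions of the Hele-Shaw problem, and limit shapes of internal aggregation \cite{Sa82,Gu,LP}.

\begin{problem}\label{pr}
Is $\Omega$ a union of balls whose centres lie in $K$?
\end{problem}

For the Laplacian this question is due to B.~Gustafsson and M.~Sakai. They showed in \cite{GS94} that $\partial\Omega\setminus K$ is real analytic and that each of its inner normals meets $K$. They answered the question affirmatively in the plane \cite{GS03,GS04}. The higher-dimensional conjecture is the subject of \cite{GS12}, where several equivalent formulations and partial results are given. To our knowledge, it has remained open for all $n\geqslant3$.

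We solve Problem~\ref{pr} for all $n$ and $\alpha$ as above. Our starting point is N.~Zorii's treatment \cite{Z} of the Gauss variational problem in fields created by charges. There the minimizer is not obtained by compactness and lower semicontinuity. Instead, {\it every} minimizing family is shown to be strong Cauchy, and perfectness provides a common strong and vague limit. We use the freedom which this leaves in the choice of the family. We construct one whose weighted potentials belong to a certain cone of functions, and then pass to the limit. Strong convergence controls the potentials, while vague convergence controls the constraint and the mass.

The cone consists, essentially, of the functions on a half-space that are convex in the variables $(x_1,\dots,x_{n-1},|x|^2)$. The main new fact is that it is invariant under the heat semigroup (Lemma~\ref{l-heat}). This fact is not tied to the stationary problem, and it also gives inner ball theorems for nonlinear diffusions (Section~\ref{sec-diff}).

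\section{Main results}\label{sec-2}

\subsection{The case of $\alpha\in(0,2]$}\label{sec-main}
Given an open half-space $H$, choose Cartesian coordinates $x=(x',x_n)$ in which $H=\{x_n>0\}$, and write $\bar x:=(x',-x_n)$. The map
\[\Pi(x):=(x',|x|^2)\]
is a diffeomorphism of $H$ onto the open convex set $\{(y,t)\in\R^{n-1}\times\R:\ t>|y|^2\}$. Another choice of such coordinates changes $\Pi$ only by an affine bijection.

\begin{definition}\label{def-C}
The cone $\CC(H)$ consists of all Borel functions $v:\R^n\to[0,\infty]$ such that:
\begin{itemize}
\item[$(\mathcal C_1)$] $v$ is finite on $H$, and $v\circ\Pi^{-1}$ is convex on $\Pi(H)$.
\item[$(\mathcal C_2)$] $v(\bar x)\geqslant v(x)$ for all $x\in H$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th-conv}
If $H$ is an open half-space with $\mu(H)=0$, then $u\in\CC(H)$.
\end{theorem}

Combining all such half-spaces, we find that at each point of $\Omega\setminus K$ the graph of $u$ is supported, on the whole of $\R^n$, by a paraboloid with vertex over $K$.

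\begin{theorem}\label{th-par}
For every $x\in\Omega\setminus K$ there exist $c\in K$ and $k>0$ such that
\begin{equation}\label{par}
u(y)\geqslant u(x)+k\bigl(|x-c|^2-|y-c|^2\bigr)\text{ \ for all $y\in\R^n$}.
\end{equation}
Moreover, $\nabla u(x)\ne0$, one can take for $c$ the first point of $K$ on the ray issuing from $x$ in the direction $\nabla u(x)$, and
\begin{equation}\label{hess}
D^2u(x)\geqslant-\frac{|\nabla u(x)|}{|x-c|}\,{\rm Id}.
\end{equation}
\end{theorem}

Call $z$ a {\it regular} boundary point of an open set $G$ if, near $z$, $\partial G$ is a $C^2$ hypersurface with $G$ on one side of it. Curvatures are taken to be positive when $G$ is a ball. Part (a) of the next corollary, with $\tau=0$, answers Problem~\ref{pr}.

\begin{corollary}\label{cor-ball}
For any $\tau\geqslant0$, the set $\Omega_\tau:=\{u>\tau\}$ has the following properties.
\begin{itemize}
\item[{\rm(a)}] $\Omega_\tau$ is a union of open balls with centres in $K$.
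\item[{\rm(b)}] For each $z\in\partial\Omega_\tau\setminus K$ there is $c\in K$ with $B(c,|z-c|)\subset\Omega_\tau$.
\item[{\rm(c)}] The inner normal at a regular point $z\in\partial\Omega_\tau\setminus K$ meets $K$. If $c(z)$ is its first point in $K$, then all principal curvatures of $\partial\Omega_\tau$ at $z$ are at most $1/|z-c(z)|$. The half-open segments $[z,c(z))$ are pairwise disjoint.
\end{itemize}
In addition, $\Omega\subset K+B(0,r_\mu)$, where $r_\mu$ is defined by $m(B(0,r_\mu))=\mu(\R^n)$.
\end{corollary}

\begin{corollary}\label{cor-half}
Let $H=\{x_n>0\}$ and $\mu(H)=0$. Then:
\begin{itemize}
\item[{\rm(a$_1$)}] $\Omega\cap H$ is a union of half-balls $B(c,r)\cap H$ with $c\in\partial H$.
\item[{\rm(b$_1$)}] $\Omega\cap H=\{0<x_n<g(x')\}$, where $g:\R^{n-1}\to[0,\infty)$ is such that $g(x')^2+|x'|^2$ is convex.
\item[{\rm(c$_1$)}] $H\setminus\Omega$ is convex with respect to the Poincar\'e metric of $H$.
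\end{itemize}
\end{corollary}

\begin{example}
These estimates are sharp. Let $\mu$ be a point mass at $c$. By uniqueness, $u$ is radial about $c$. Hence the curvature bound in Corollary~\ref{cor-ball}(c) is an equality, and so is (\ref{hess}) in all directions orthogonal to $x-c$. For $\alpha=2$ we also have $\Omega=B(c,r_\mu)$.
\end{example}

\subsection{The case of $\alpha=2$}
A bounded open set $D$ is a {\it subharmonic quadrature domain} for $\mu$ if $\mu$ is concentrated on $D$ and
\[\int s\,d\mu\leqslant\int_Ds\,dm\]
for all $m$-integrable subharmonic functions $s$ on $D$.

\begin{corollary}\label{cor-quad}
Let $n\geqslant3$. Every subharmonic quadrature domain $D\subset\R^n$ for $\mu$ satisfies $D\setminus K=\Omega\setminus K$, and is a union of open balls with centres in $K$.
\end{corollary}

\subsection{Nonlinear diffusion}\label{sec-diff}
$\bullet$ In this subsection and in Section~\ref{sec-pr4}, the case $\alpha=n=2$ is also allowed.

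Let $\varphi:[0,\infty)\to[0,\infty)$ be convex, with $\varphi(0)=0$. By a {\it solution} of
\begin{equation}\label{pme}
\partial_t\rho+(-\Delta)^{\alpha/2}\varphi(\rho)=0
\end{equation}
we mean a bounded Borel function $\rho(t,x)=\rho_t(x)\geqslant0$ on $[0,\infty)\times\R^n$ with $\sup_t\int\rho_t\,dm<\infty$ such that, for every $t>0$,
\begin{equation}\label{weak}
|\xi|^\alpha\,\widehat{w_t}=\widehat{\rho_0}-\widehat{\rho_t},\qquad\text{where \ }w_t:=\int_0^t\varphi(\rho_s)\,ds.
\end{equation}
This is the usual weak formulation, integrated in time. As shown in Section~\ref{sec-pr4}, $w_t$ agrees a.e.\ with a continuous function, and we always take this version.

\begin{theorem}\label{th-diff}
Let $\rho$ be a solution of {\rm(\ref{pme})} such that $\rho_0$ vanishes outside a compact convex set $K$, and let $t>0$. Then $w_t\in\CC(H)$ for every open half-space $H$ disjoint from $K$. Furthermore, inequality {\rm(\ref{par})} and assertions {\rm(a)--(c)} of Corollary~{\rm\ref{cor-ball}} hold with $w_t$ and $\{w_t>0\}$ in place of $u$ and $\Omega$.
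\end{theorem}

For $\varphi(r)=(r-1)^+$, equation (\ref{pme}) is the one-phase Stefan problem, and $\{w_t>0\}$ is the region that has melted by time $t$. Powers of $r$ give the following result.

\begin{corollary}\label{cor-pme}
Let $n\geqslant2$ and $\gamma>1$. Let $\rho$ solve the porous medium equation $\partial_t\rho=\Delta\rho^\gamma$ in $\R^n$, with bounded data $\rho_0\geqslant0$ vanishing outside a compact convex set $K$. For every $t>0$, the positivity set $\{\rho_t>0\}$ is a union of open balls with centres in $K$. In particular, at each point $z\notin K$ of the free boundary it contains a touching ball of radius at least ${\rm dist}(z,K)$.
\end{corollary}

No nondegeneracy or continuity of the initial data is required here.

\subsection{Remark}\label{sec-rem}
For $\alpha=2$, the inner ball property, its formulations in Corollary~\ref{cor-half}, and the formulation by nonintersecting normals all come from \cite{GS03,GS04,GS12}, where they are proved for $n=2$. The assertion that the normals meet $K$ is in \cite{GS94}. The inclusion $\Omega\subset K+B(0,r_\mu)$ is, for $\alpha=2$, essentially Sakai's theorem \cite{Sa98}; here it follows from a comparison of volumes.

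For the porous medium equation, the closest results known to us are the Lipschitz regularity of the interface obtained by reflection in \cite{CVW}, and its smoothness for large times \cite{KKV}. Corollary~\ref{cor-pme} gives a one-sided second-order bound at all times.

Several ingredients of our proofs are borrowed. Condition $(\mathcal C_2)$ is the reflection inequality used in \cite{CVW,GS94}. The iteration in Section~\ref{sec-pr1} is a continuous form of the divisible sandpile \cite{LP}, and that in Section~\ref{sec-pr4} is a variant of the scheme of Berger, Br\'ezis, and Rogers \cite{BBR}. The principle that convexity preserved by a linear semigroup survives optimal stopping is familiar in probability, see e.g.\ \cite{H}. Identity (\ref{walk}) is a ``dimension walk'' of the kind used for zonal convolutions \cite{BzC}.

\section{Preliminary results}\label{sec-3}

\subsection{On potentials and resolvents}

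\begin{lemma}\label{l-unif}
Let $\nu_j,\nu\in\mathcal A$. Then $U^\nu$ is bounded and continuous. If $\nu_j\to\nu$ strongly, then $U^{\nu_j}\to U^\nu$ uniformly on $\R^n$.
\end{lemma}

\begin{proof}
Split the integral (\ref{kappa}) at $t=r$, and write $\kappa=\kappa_r+\kappa^r$, where $\kappa_r$ comes from $t<r$. Both parts are positive definite, $\int\kappa_r\,dm=Cr^{\alpha/2}$, and $\kappa^r$ is bounded and continuous because $\alpha<n$. Thus $U^\nu$ differs by at most $Cr^{\alpha/2}$ from the bounded continuous function $\kappa^r*\nu$, which proves the first claim. The Cauchy--Schwarz inequality for the kernel $\kappa^r$ gives
\[|U^{\nu_j}-U^\nu|\leqslant Cr^{\alpha/2}+\kappa^r(0)^{1/2}\,\|\nu_j-\nu\|.\]
Let $j\to\infty$, and then $r\to0$.
\end{proof}

Fix $h>0$. The function $z\mapsto(1+hz^{\alpha/2})^{-1}$ is completely monotone, since $\alpha\leqslant2$. It equals $1$ at $0$ and vanishes at $\infty$. By Bernstein's theorem, it is the Laplace transform of a probability measure $\omega_h$ on $(0,\infty)$. Put
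\begin{equation}\label{J}
j_h:=\int_0^\infty p_t\,d\omega_h(t),\qquad J_h\nu:=j_h*\nu.
\end{equation}
Then $j_h$ is a radially decreasing probability density with Fourier transform $(1+h|\xi|^\alpha)^{-1}$, and $(j_h)$ is an approximate identity as $h\to0$. These facts also hold for $\alpha=n=2$.

Since $z^{-\alpha/2}=h\sum_{i\geqslant1}(1+hz^{\alpha/2})^{-i}$, uniqueness for the Laplace transform gives $h\sum_{i\geqslant1}\omega_h^{*i}=t^{\alpha/2-1}dt/\Gamma(\alpha/2)$. Therefore, by (\ref{kappa}), every positive measure $\nu$ satisfies
\begin{equation}\label{res}
U^\nu=h\sum_{i\geqslant1}J_h^i\nu=J_hU^\nu+hJ_h\nu\text{ \ everywhere on $\R^n$}.
\end{equation}

\subsection{A convexity lemma on the circle}

\begin{lemma}\label{l-circle}
Let $a\geqslant0$, and let $F:(-1,1)\to[0,\infty)$ be convex. Then the function $G:(-1,1)\to[0,\infty]$ defined by
\[G(\cos\theta):=\int_0^{2\pi}e^{a\cos(\theta-\vartheta)}F(\cos\vartheta)\,d\vartheta,\qquad0<\theta<\pi,\]
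is convex.
\end{lemma}

\begin{proof}
The function $F$ is the increasing limit of positive parts of maxima of finitely many supporting lines. Each of these is a uniform limit on $[-1,1]$ of smooth convex functions. So we may suppose that $F$ is smooth and convex on $[-1,1]$.

For $\beta>-1$ and $\xi,\eta\in(-1,1)$, set
\begin{gather*}
S_\beta(z):=\sum_{i\geqslant0}\frac{(z/4)^i}{i!\,\Gamma(i+\beta+1)},\\
N_\beta(\xi,\eta):=e^{a\xi\eta}(1-\eta^2)^\beta S_\beta\bigl(a^2(1-\xi^2)(1-\eta^2)\bigr)>0.
\end{gather*}
Termwise differentiation gives $S_\beta'=S_{\beta+1}/4$ and $\frac d{dw}\bigl[w^{\beta+1}S_{\beta+1}(bw)\bigr]=w^\beta S_\beta(bw)$. Consequently,
\[\partial_\xi N_\beta=a\eta N_\beta-\tfrac12a^2\xi N_{\beta+1},\qquad\partial_\eta N_{\beta+1}=a\xi N_{\beta+1}-2\eta N_\beta,\]
and hence
\begin{equation}\label{walk}
\partial_\xi N_\beta=-\tfrac a2\,\partial_\eta N_{\beta+1}.
\end{equation}
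Now $S_{-1/2}(z)=\pi^{-1/2}\cosh\sqrt z$. Pairing $\vartheta$ with $2\pi-\vartheta$, we get
\begin{align*}
G(\cos\theta)&=2\int_0^\pi e^{a\cos\theta\cos\vartheta}\cosh(a\sin\theta\sin\vartheta)F(\cos\vartheta)\,d\vartheta\\
&=2\sqrt\pi\int_{-1}^1N_{-1/2}(\cos\theta,\eta)F(\eta)\,d\eta.
\end{align*}
Apply (\ref{walk}) with $\beta=-1/2$ and then with $\beta=1/2$, integrating by parts each time. There are no boundary terms, for $N_{\beta+1}$ vanishes at $\eta=\pm1$. We obtain
\[G''(\xi)=\frac{\sqrt\pi\,a^2}2\int_{-1}^1N_{3/2}(\xi,\eta)F''(\eta)\,d\eta\geqslant0.\qedhere\]
\end{proof}

\subsection{Invariance properties of the cone $\CC(H)$}
Fix $H=\{x_n>0\}$. The following three properties are immediate from Definition~\ref{def-C}.
\begin{itemize}
\item[(i)] Every nonnegative Borel function that vanishes on $H$ belongs to $\CC(H)$.
\item[(ii)] Let $\Phi:[0,\infty)^2\to[0,\infty)$ be convex and nondecreasing in each variable, extended to infinite arguments by monotone limits. If $v_1,v_2\in\CC(H)$, then $\Phi(v_1,v_2)\in\CC(H)$.
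\item[(iii)] $\CC(H)$ is closed under pointwise limits of sequences, and under integration in a parameter against a positive measure, provided the result is finite on $H$.
\end{itemize}

\begin{lemma}\label{l-heat}
Let $v$ be either an $m$-integrable function in $\CC(H)$, or a finite positive measure with $v(H)=0$. Then $p_t*v\in\CC(H)$ for all $t>0$, and $J_hv\in\CC(H)$ for all $h>0$.
\end{lemma}

\begin{proof}
The lines not parallel to the last axis meet $\Pi(H)$ exactly in the images of the semicircles
\begin{equation}\label{semi}
x(\theta)=c+r\cos\theta\;e+r\sin\theta\;e_n,\qquad0<\theta<\pi,
\end{equation}
where $r>0$, $c,e\in\partial H$, $|e|=1$, and $e_n=(0,\dots,0,1)$. Indeed, $|x(\theta)|^2=|c|^2+r^2+2r\cos\theta\;c\cdot e$, so $\Pi(x(\theta))$ is affine in $\cos\theta$, and every such line arises in this way. The function $p_t*v$ is finite and continuous. To verify $(\mathcal C_1)$ for it, it is therefore enough to show that it is a convex function of $\cos\theta$ along each semicircle (\ref{semi}).

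\smallskip
{\it Step 1.} Let $v$ be a finite positive measure with $v(H)=0$. If $y_n\leqslant0$, then
\[|x(\theta)-y|^2=r^2+|y-c|^2-2r\cos\theta\;(y-c)\cdot e+2r|y_n|\sqrt{1-\cos^2\theta}\]
is concave in $\cos\theta$. Thus $p_t(x(\theta)-y)$ is convex in $\cos\theta$. Also, $|\bar x-y|\leqslant|x-y|$ for $x\in H$. Integrating with respect to $dv(y)$, we obtain $p_t*v\in\CC(H)$.

\smallskip
{\it Step 2.} Let $v\in\CC(H)$ be integrable and {\it even}, that is, $v(\bar x)=v(x)$. Then $p_t*v$ is even, so $(\mathcal C_2)$ holds. Given a semicircle (\ref{semi}), use the cylindrical coordinates
\[y=c+z+\varrho\cos\vartheta\;e+\varrho\sin\vartheta\;e_n,\qquad z\perp e,e_n,\quad\varrho>0,\quad0\leqslant\vartheta<2\pi.\]
(If $n=2$, the variable $z$ is absent.) For fixed $z$ and $\varrho$, the points $y$ with $0<\vartheta<\pi$ form another semicircle of type (\ref{semi}). By $(\mathcal C_1)$ and evenness, $v(y)=F_{z,\varrho}(\cos\vartheta)$ for $\vartheta\ne0,\pi$, where $F_{z,\varrho}\geqslant0$ is convex on $(-1,1)$. Since
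\[|x(\theta)-y|^2=r^2+\varrho^2+|z|^2-2r\varrho\cos(\theta-\vartheta),\]
the value $(4\pi t)^{n/2}(p_t*v)(x(\theta))$ equals
\[\iint e^{-(r^2+\varrho^2+|z|^2)/4t}\biggl(\int_0^{2\pi}e^{\frac{r\varrho}{2t}\cos(\theta-\vartheta)}F_{z,\varrho}(\cos\vartheta)\,d\vartheta\biggr)\varrho\,d\varrho\,dz.\]
By Lemma~\ref{l-circle}, the inner integral is convex in $\cos\theta$. Hence so is the whole expression.

\smallskip
{\it Step 3.} For any integrable $v\in\CC(H)$, let $\tilde v$ be the even extension of $v|_H$, set equal to $0$ on $\partial H$. By $(\mathcal C_2)$, the function $v-\tilde v$ is nonnegative. It is also integrable and vanishes on $H$. Step~1 applies to $v-\tilde v$ and Step~2 to $\tilde v$, whence $p_t*v\in\CC(H)$.

Finally, $J_hv$ is finite on $H$. Indeed, $v$ has finite mass and a locally bounded density on $H$, while $j_h$ is integrable and bounded away from the origin. So $J_hv\in\CC(H)$ by (\ref{J}) and (iii).
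\end{proof}

\subsection{Supporting paraboloids}
Given a nonempty compact convex set $K$, call an open half-space {\it admissible} if its closure is disjoint from $K$.

\begin{lemma}\label{l-par}
Suppose that $v\in\CC(H)$ for every admissible $H$, and that $v(y)\to0$ as $|y|\to\infty$. If $x\notin K$ and $v(x)>0$, then there are $c\in K$ and $k>0$ with
\begin{equation}\label{parv}
v(y)\geqslant v(x)+k\bigl(|x-c|^2-|y-c|^2\bigr)\text{ \ for all $y\in\R^n$}.
\end{equation}
Moreover, $c$ can be chosen so that the segment $[x,c)$ does not meet $K$.
\end{lemma}

\begin{proof}
Every point outside $K$ lies in an admissible half-space, so $v$ is continuous on $\R^n\setminus K$. For a half-space $H$, let $\mathcal Q(H)$ be the space of affine functions of $\Pi$. In the coordinates attached to $H$, these are the functions $a|y|^2+b\cdot y'+b_0$.

Fix an admissible $H_0\ni x$. By $(\mathcal C_1)$, there is $q_0\in\mathcal Q(H_0)$ with $q_0\leqslant v$ on $H_0$ and $q_0(x)=v(x)$. Put $\zeta:=\nabla q_0(x)$.

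Now let $H$ be {\it any} admissible half-space containing $x$. As $\Pi$ is a diffeomorphism on $H$, there is a unique $q_H\in\mathcal Q(H)$ with $q_H(x)=v(x)$ and $\nabla q_H(x)=\zeta$. Near $x$ we have
\[v(y)-q_H(y)\geqslant q_0(y)-q_H(y)=O(|y-x|^2).\]
The convex function $(v-q_H)\circ\Pi^{-1}$ thus vanishes at $\Pi(x)$ and has nonnegative directional derivatives there. Hence $v\geqslant q_H$ on $H$. This inequality extends to $\partial H$ by continuity, and then to all of $\R^n$ by $(\mathcal C_2)$, since $q_H$ is even.

Because $q_H(x)>0$ and $v$ vanishes at infinity, the coefficient of $|y|^2$ in $q_H$ is negative. Therefore
\[q_H(y)=v(x)+k_H\bigl(|x-c_H|^2-|y-c_H|^2\bigr),\qquad k_H>0,\quad c_H\in\partial H,\]
and $\zeta=2k_H(c_H-x)$. In particular, $\zeta\ne0$, and the ray $R:=\{x+s\zeta:\ s\geqslant0\}$ meets $\partial H$ at $c_H=x+s_H\zeta$, where $s_H=1/(2k_H)$.

If $R$ were disjoint from $K$, strict separation would give an admissible $H\supset R$, which is impossible by the above. Let $c=x+s_*\zeta$, $s_*>0$, be the first point of $K$ on $R$. For $0<s<s_*$, strict separation gives an admissible $H$ containing the segment $[x,x+s\zeta]$, and then $s<s_H<s_*$. Letting $s\uparrow s_*$ in the inequality $v\geqslant q_H$, we obtain (\ref{parv}) with $k=1/(2s_*)$.
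\end{proof}

\begin{lemma}\label{l-ball}
Under the hypotheses of Lemma~{\rm\ref{l-par}}, suppose moreover that $v$ is lower semicontinuous. Then for each $\tau\geqslant0$, the set $G:=\{v>\tau\}$ has properties {\rm(a)--(c)} of Corollary~{\rm\ref{cor-ball}}.
\end{lemma}

\begin{proof}
The set $G$ is open, so each $x\in G\cap K$ is the centre of a ball contained in $G$. If $x\in G\setminus K$, then by (\ref{parv}), $G$ contains the ball $B(c,r)$ with
\[r^2=|x-c|^2+\frac{v(x)-\tau}k,\]
and this ball contains $x$. This proves (a).

For (b), take $x_j\in G$ with $x_j\to z$. By (a), there are $c_j\in K$ with $B(c_j,|x_j-c_j|)\subset G$. Any limit point $c$ of $(c_j)$ is as required.

If $z$ is regular, the ball in (b) is internally tangent to $\partial G$ at $z$. Hence $c$ lies on the inner normal, $|z-c|\geqslant|z-c(z)|$, and the curvature bound follows. If $y\in[z,c(z))$, then the closed ball with centre $y$ and radius $|y-z|$ lies in $B(c,|z-c|)\cup\{z\}$. Thus $z$ is the unique point of $\R^n\setminus G$ nearest to $y$. So $y$ determines $z$, which completes the proof of (c).
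\end{proof}

\section{Proofs of the main results}\label{sec-4}

\subsection{Proof of Theorem~\ref{th-ex}}\label{sec-pr1}
Expanding the energy, we have for all $\nu,\nu'\in\mathcal A$
\begin{equation}\label{id}
I_f(\nu)-I_f(\nu')=\|\nu-\nu'\|^2+2\int\bigl(U^\mu-U^{\nu'}\bigr)\,d(\nu'-\nu).
\end{equation}
If $\nu'$ satisfies $(\mathcal P_1)$ and $(\mathcal P_2)$, the last integral is nonnegative. Such a $\nu'$ is therefore the unique minimizer of $I_f$ over $\mathcal A$. It remains to construct it, which we do in three steps.

\smallskip
{\it Step 1.} Fix $h>0$, write $J:=J_h$, and define
\begin{equation}\label{iter}
v^0:=0,\qquad v^{k+1}:=J\bigl((v^k-h)^+\bigr)+hJ\mu.
\end{equation}
By induction and (\ref{res}), the functions $v^k$ are integrable, and $v^k\leqslant v^{k+1}\leqslant U^\mu$. Integrating (\ref{iter}) gives
\[\int\min(v^k,h)\,dm=h\mu(\R^n)-\int(v^{k+1}-v^k)\,dm\leqslant h\mu(\R^n).\]
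Set $v_h:=\lim_kv^k$ and $\nu_h:=\min(1,v_h/h)\,m$. By monotone convergence,
\begin{equation}\label{mass}
\nu_h\in\mathcal A,\qquad\nu_h(\R^n)\leqslant\mu(\R^n),
\end{equation}
and $v_h=J\bigl((v_h-h)^+\bigr)+hJ\mu$. Adding $hJ\nu_h$ to both sides yields $v_h+hJ\nu_h=Jv_h+hJ\mu$, and hence, by induction,
\[v_h+h\sum_{i=1}^kJ^i\nu_h=J^kv_h+h\sum_{i=1}^kJ^i\mu.\]
Here $0\leqslant J^kv_h\leqslant J^kU^\mu=h\sum_{i>k}J^i\mu$. By (\ref{res}), the right-hand side of the last display thus lies between $h\sum_{i\leqslant k}J^i\mu$ and $U^\mu$. Letting $k\to\infty$, we get
\begin{equation}\label{vh}
v_h=U^\mu-U^{\nu_h}\text{ \ everywhere on $\R^n$}.
\end{equation}

\smallskip
{\it Step 2.} Let $\nu\in\mathcal A$. On the set $\{v_h\geqslant h\}$ we have $\nu\leqslant m=\nu_h$. On its complement, $v_h\,\nu\leqslant v_h\,m=h\,\nu_h$. Hence $\int v_h\,d(\nu-\nu_h)\leqslant h\mu(\R^n)$, and (\ref{id}) together with (\ref{vh}) gives
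\[I_f(\nu_h)+\|\nu-\nu_h\|^2\leqslant I_f(\nu)+2h\mu(\R^n).\]
So $(\nu_h)$ is a minimizing family as $h\to0$. Take $\nu=\nu_{h'}$, interchange $h$ and $h'$, and add the two inequalities. This gives
\[\|\nu_h-\nu_{h'}\|^2\leqslant(h+h')\,\mu(\R^n).\]
The kernel being perfect, $\nu_h$ converges strongly and vaguely, as $h\to0$, to a positive measure $\lambda$.

\smallskip
{\it Step 3.} Vague convergence and (\ref{mass}) show that $\lambda\in\mathcal A$ and $\lambda(\R^n)\leqslant\mu(\R^n)$. Strong convergence and Lemma~\ref{l-unif} then show that $U^{\nu_h}\to U^\lambda$ uniformly. By (\ref{vh}),
\begin{equation}\label{lim}
v_h\to u=U^\mu-U^\lambda\text{ \ pointwise on $\R^n$},
\end{equation}
and uniformly where $U^\mu$ is finite. In particular $u\geqslant0$, which is $(\mathcal P_1)$.

The function $u$ is lower semicontinuous. Given $\varepsilon>0$, for all small $h$ we have $v_h\geqslant h$, and so $\nu_h=m$, on the open set $\{u>\varepsilon\}$. By vague convergence, $\lambda=m$ on that set. Since $\varepsilon$ is arbitrary, $(\mathcal P_2)$ follows.\qed

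\subsection{Proof of Theorem~\ref{th-conv}}
We claim that all the functions $v^k$ in (\ref{iter}) belong to $\CC(H)$. This is clear for $k=0$. If $v^k\in\CC(H)$, then $(v^k-h)^+$ is integrable and belongs to $\CC(H)$, by (ii). Lemma~\ref{l-heat}, applied to this function and to $\mu$, gives $v^{k+1}\in\CC(H)$.

All the $v^k$ are majorized by $U^\mu$, which is finite on $H$. Hence (iii) yields first $v_h\in\CC(H)$ and then, by (\ref{lim}), $u\in\CC(H)$.\qed

\subsection{Proofs of Theorem~\ref{th-par} and Corollaries~\ref{cor-ball}, \ref{cor-half}, and \ref{cor-quad}}
Since $0\leqslant u\leqslant U^\mu$, the function $u$ vanishes at infinity. By Theorem~\ref{th-conv}, Lemmas~\ref{l-par} and \ref{l-ball} apply to $v=u$. This gives (\ref{par}) and Corollary~\ref{cor-ball}(a)--(c).

Near a point $x\in\Omega\setminus K$ we have $\mu=0$ and $\lambda=m$, so $u$ is smooth there. As equality holds in (\ref{par}) at $y=x$, we get $\nabla u(x)=2k(c-x)$ and $D^2u(x)\geqslant-2k\,{\rm Id}$. This proves the rest of Theorem~\ref{th-par}.

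By Theorem~\ref{th-ex}, $m(\Omega)\leqslant\mu(\R^n)$. Every ball in $\Omega$ therefore has radius at most $r_\mu$, and the last assertion of Corollary~\ref{cor-ball} follows from (a).

Let now $\mu(H)=0$ and $x\in\Omega\cap H$. Choose $c\in K$ and $r$ with $x\in B(c,r)\subset\Omega$. As $c\notin H$, the segment $[x,c]$ meets $\partial H$ at some point $c'$, and
\[x\in B(c',r-|c-c'|)\subset B(c,r).\]
This proves (a$_1$). It follows that $\Omega\cap H=\{0<x_n<g(x')\}$, where $g(x')^2+|x'|^2$ is the supremum of $|x'|^2$ and of the affine functions $r^2-|c|^2+2c\cdot x'$ corresponding to the half-balls in (a$_1$). Since $\Omega$ is bounded, $g$ is finite, and (b$_1$) follows.

The set $\Pi(H\setminus\Omega)$ is convex, being the zero set of a nonnegative convex function. The map $\Pi$ takes the Poincar\'e geodesics, that is, the semicircles (\ref{semi}) and the vertical half-lines, into straight lines. This proves (c$_1$).

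Finally, let $\alpha=2$, and let $D$ be a subharmonic quadrature domain for $\mu$. Testing with $-\kappa(x-\cdot)$ for all $x$, and with $\kappa(x-\cdot)$ for $x\notin D$, we see that $U^{m|_D}\leqslant U^\mu$, with equality off $D$. By Theorem~\ref{th-ex}, $\lambda=m|_D$ and $\Omega\subset D$. Given $z\notin K\cup\Omega$, consider the open set
\[V:=\bigl\{y:\ |y-c|>|z-c|\text{ \ for all $c\in K$}\bigr\}.\]
It is disjoint from $K$. It is also disjoint from $\Omega$, for a ball centred in $K$ that meets $V$ must contain $z$. Hence $\lambda=\mu+\Delta u=0$ on $V$, and so $V\cap D=\varnothing$. But $V$ contains $z+\varepsilon(z-c_0)$ for every $\varepsilon>0$, where $c_0$ is the point of $K$ nearest to $z$. As $D$ is open, $z\notin D$.

Thus $D=\Omega\cup(D\cap K)$, and Corollary~\ref{cor-quad} follows from Corollary~\ref{cor-ball}(a).\qed

\subsection{Proofs of Theorem~\ref{th-diff} and Corollary~\ref{cor-pme}}\label{sec-pr4}
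Let $0\leqslant\rho\leqslant M$. After a linear change of time, and after modifying $\varphi$ outside $[0,M]$, we may assume that $\varphi$ is convex on $\R$, vanishes on $(-\infty,0]$, and is $1$-Lipschitz. Then both $\varphi(r)$ and $r-\varphi(r)$ are nondecreasing.

The function $w_t$ is bounded and integrable, and (\ref{weak}) gives $w_t=J_1(w_t+\rho_0-\rho_t)$ a.e. So $w_t$ has a uniformly continuous version. Being integrable, this version vanishes at infinity. In view of Lemmas~\ref{l-par} and \ref{l-ball}, it is enough to prove that $w_t\in\CC(H)$ whenever $H\cap K=\varnothing$.

\smallskip
{\it Step 1.} Fix $h>0$, write $J:=J_h$, and define
\[\rho^0:=\rho_0,\qquad\rho^{k+1}:=T\rho^k,\qquad\text{where \ }Tg:=g-\varphi(g)+J\varphi(g).\]
By the monotonicity of $\varphi(r)$ and $r-\varphi(r)$, the map $T$ preserves the bounds $0\leqslant g\leqslant M$. For the same reason it is a contraction in $L^1$, and it clearly preserves the integral. Hence the differences $d^k:=\rho^{k+1}-\rho^k=J\varphi(\rho^k)-\varphi(\rho^k)$ satisfy
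\begin{equation}\label{eps}
\|d^k\|_{L^1}\leqslant\varepsilon_h:=\|J_h\varphi(\rho_0)-\varphi(\rho_0)\|_{L^1},\qquad\lim_{h\to0}\varepsilon_h=0.
\end{equation}

Put $w^k:=h\sum_{i<k}\varphi(\rho^i)$, so that $w^0=0$. Then $h\rho^k=h\rho_0+Jw^k-w^k$, and therefore
\[w^{k+1}=\Phi\bigl(w^k,\;h\rho_0+Jw^k\bigr),\qquad\text{where \ }\Phi(a,b):=a+h\varphi\Bigl(\frac{b-a}h\Bigr).\]
The function $\Phi$ is convex and nondecreasing in each variable, while $\rho_0\in\CC(H)$ by (i). By (ii), Lemma~\ref{l-heat}, and induction,
\begin{equation}\label{wk}
w^k,\,Jw^k\in\CC(H)\text{ \ for all $k$}.
\end{equation}

\smallskip
{\it Step 2.} For $s=(k+\theta)h$, where $0\leqslant\theta<1$, set
\[g_s:=J\varphi(\rho^k)-\varphi(\rho_s),\qquad e_s:=\rho^k+\theta d^k-\rho_s,\qquad G_s:=\int_0^sg_{s'}\,ds'.\]
The functions $g_s$ and $e_s$ are bounded in $L^1\cap L^\infty$, uniformly in $s$ and $h$. Since $h|\xi|^\alpha\widehat{j_h}=1-\widehat{j_h}$, it follows from (\ref{weak}) that
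\begin{equation}\label{eG}
\widehat{e_s}=-|\xi|^\alpha\,\widehat{G_s}.
\end{equation}
For fixed $\xi$, the derivative of $|\xi|^\alpha|\widehat{G_s}|^2$ in $s$ thus equals $-2\,{\rm Re}\bigl(\widehat{g_s}\,\overline{\widehat{e_s}}\bigr)$ a.e. Integrating and using Plancherel's theorem, we get\footnote{For $\alpha<n$, the left-hand side of (\ref{en}) is the energy $\|e_t\|^2$. So this is again an estimate in the strong topology.}
\begin{equation}\label{en}
(2\pi)^{-n}\int|\xi|^\alpha|\widehat{G_t}|^2\,d\xi=-2\int_0^t\!\!\int g_se_s\,dm\,ds.
\end{equation}
As $\varphi$ is nondecreasing and $1$-Lipschitz,
\[g_se_s=\bigl(\varphi(\rho^k)-\varphi(\rho_s)+d^k\bigr)\bigl(\rho^k-\rho_s+\theta d^k\bigr)\geqslant-2M|d^k|.\]
By (\ref{eps}), the quantity (\ref{en}) is at most $4Mt\varepsilon_h$.

\smallskip
{\it Step 3.} Fix $t$, take $h=t/k$, and let $k\to\infty$. Then $G_t=J_hw^k-w_t$, and we use this continuous version of $G_t$. The functions $G_t$ and $\widehat{G_t}$ are bounded uniformly in $k$. Splitting the frequencies into a small ball and its complement, we infer from Step~2 that $G_t\to0$ in $L^2$.

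For any $\eta>0$, (\ref{eG}) gives $G_t=J_\eta G_t-\eta J_\eta e_t$, and so
\[\sup|G_t|\leqslant\sup|J_\eta G_t|+\eta M.\]
For fixed $\eta$, the first term on the right tends to $0$. Indeed, $j_\eta$ is the sum of an $L^2$ function and a function of arbitrarily small $L^1$ norm. Since $\eta$ is arbitrary, $J_hw^k\to w_t$ uniformly. By (\ref{wk}) and (iii), $w_t\in\CC(H)$, and Theorem~\ref{th-diff} is proved.

\smallskip
For Corollary~\ref{cor-pme} we use the following standard facts \cite{V}. The solution is bounded, conserves mass, and satisfies the equation in the sense of distributions with initial value $\rho_0$; hence (\ref{weak}) holds. It is continuous for $t>0$, and $t\mapsto t^{1/(\gamma-1)}\rho_t(x)$ is nondecreasing.

It follows that $\int_0^t\rho_s(x)^\gamma\,ds$ is continuous in $x$, and that it is positive exactly when $\rho_t(x)>0$. Thus $\{\rho_t>0\}=\{w_t>0\}$, and Theorem~\ref{th-diff} applies.\qed

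\section{On possible extensions}
The restriction $\alpha\leqslant2$ enters through (\ref{J}), which represents the resolvent as a positive mixture of heat kernels. This representation is unavailable for $\alpha>2$, and we make no claim in that range. The convexity of $\varphi$ in Theorem~\ref{th-diff} is needed for the convexity of $\Phi$, so fast diffusion is not covered. Finally, Corollary~\ref{cor-pme} bounds the curvature of the interface on one side only. Whether it can be used to prove that the interface is smooth outside $K$ at all positive times is not decided here.

\end{document}
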